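\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\SLZ}{\operatorname{SL}_2(\ZZ)}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[An elementary proof of unbounded denominators]{An elementary
proof of the unbounded denominator property for noncongruence
subgroups of $\SLZ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Kurth and Long that type I(A)
noncongruence character groups of $\G_0(M)$, with $M$ square-free,
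have the unbounded denominator property. The main tools are Jensen's
inequality, the box principle and Dirichlet's theorem on primes. The
argument applies to every noncongruence subgroup, so it also reproves
the theorem of Calegari, Dimitrov and Tang.
\end{abstract}

\maketitle

\section{Introduction}

A congruence modular form with algebraic Fourier coefficients has
bounded denominators. Atkin and Swinnerton-Dyer \cite{ASD} observed
that noncongruence forms behave differently, which suggested that the
congruence property can be read off from a single Fourier expansion.

Throughout, a \emph{modular form} is a form of integral weight for a
finite index subgroup of $\SLZ$, holomorphic on the upper half plane
$\HH$ and meromorphic at the cusps. A \emph{modular function} is such
a form of weight $0$. Fourier expansions are taken at infinity, in
fractional powers of $q=e^{2\pi iz}$. Let $\G$ be a noncongruence
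subgroup of finite index, and let $\G^c$ be the smallest congruence
subgroup containing it. Following \cite{KL09}, we consider the
\textbf{condition (UBD)} on $\G$:
\begin{quote}
\emph{If a modular form for $\G$ has algebraic Fourier coefficients
and is not modular for $\G^c$, then no multiple of it by a nonzero
algebraic integer has algebraically integral coefficients.}
\end{quote}

Kurth and Long \cite{KL08,KL09} studied this condition for the
\emph{character groups} of a congruence subgroup $\G^0$, that is, its
normal subgroups $\G$ with finite abelian quotient. Such a group has
\emph{type I(A)} if the covering of modular curves
$X_\G\to X_{\G^0}$ ramifies only over cusps and $\G$ maps onto
$H_1(X_{\G^0},\ZZ)$. Their main result is the following.

\begin{theorem}[{\cite[Theorem 1]{KL09}}]\label{thm:KL}
Suppose that $M$ is square-free and that $\G_0(M)$ has positive genus.
Then (UBD) holds for all noncongruence character groups of $\G_0(M)$
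of type I(A).
\end{theorem}

The purpose of this note is to give a simple proof. It makes no use of
the special shape of the group, so what we prove is the general
statement, first established by Calegari, Dimitrov and Tang.

\begin{theorem}[\cite{CDT}]\label{thm:all}
The condition (UBD) holds for all noncongruence subgroups of finite
index in $\SLZ$.
\end{theorem}

This includes Theorems 2 and 3 of \cite{KL09}, on character groups of
type II, as well.

The argument in \cite{KL09} goes through the Manin--Drinfeld theorem,
Takagi's description of the modular units of square-free level, and an
induction with differential operators from \cite{KL08}. The argument
in \cite{CDT} plays two estimates against each other. First, the
degree of the field generated by the integral modular functions of a
given level exceeds that of its congruence part by at most a
logarithmic factor. This is deduced from an arithmetic holonomy bound,
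the uniformization of $\CC\setminus\mu_N$ and Nevanlinna theory.
Second, given a counterexample $f$, each dilate $f(\ell z)$ at least
doubles the excess. This is deduced from Ihara's lemma and the
congruence subgroup property of $\operatorname{SL}_2(\ZZ[1/\ell])$.
The holonomy bound has since received other proofs
(\cite{BC}, \cite[Appendix B]{CDT24}), while the remaining ingredients
are still present in the recent quantitative version of Guo \cite{Guo}.

We keep the two-estimate plan of \cite{CDT} and prove both estimates
directly. In Section \ref{sec:upper}, Jensen's inequality on one
horizontal line replaces the uniformization and the Nevanlinna theory.
In Section \ref{sec:lower}, a product of three elementary matrices
replaces Ihara's lemma and the congruence subgroup property. To our
knowledge these two steps are new. The counting in Proposition
\ref{prop:upper} is the box principle of Perelli and Zannier \cite{PZ},
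as used in \cite[Appendix B]{CDT24} and \cite{Guo}. Making a matrix
entry prime by elementary operations is a familiar device from the
congruence subgroup problem (cf.\ \cite{BMS,Men}).

Apart from basic facts on modular forms and quadratic reciprocity, we
quote two classical results.
\begin{itemize}
\item (Dirichlet; see \cite[Chapter VI]{Ser}.) The sum of the
reciprocals of the primes in a reduced residue class diverges.
\item (\cite[Theorem 3.52]{Shi}.) For $k\ge2$, the space of cusp forms
of weight $k$ for $\G_1(L)$ has a basis in $\ZZ[[q]]$.
\end{itemize}
The appendix contains the routine passage from algebraic to rational
coefficients.

We write $\eta$, $\Delta=\eta^{24}$ and $j$ for the usual functions,
and put
\[
T=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
U=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
For an integer $L\ge2$, let $R_L$ be the ring of modular functions
that have an expansion in $\ZZ((q))$ and are fixed by $U^L$. They are
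fixed by $T$ too. Let $G_L$ be the subgroup of $\SLZ$ fixing every
element of $R_L$.

\section{Integral modular functions fixed by $T$ and
$U^L$}\label{sec:upper}

For a cusp form $F$ of weight $k$, the quantity
\[
\|F\|=\sup_{z\in\HH}\,(\im z)^{k/2}|F(z)|
\]
is finite. It is a norm in each weight, and
$\|FF'\|\le\|F\|\,\|F'\|$.

If $F$ is invariant under $U^L$ and vanishes to high order at
infinity, then it is also very small near the cusp $-1/L$. This forces
its leading coefficient to be small.

\begin{lemma}\label{lem:jensen}
Let $F=aq^m+O(q^{m+1})$, $m\ge1$, be a cusp form of weight $k>0$ for a
finite index subgroup containing $T$ and $U^L$. Then
\[
|a|\le(4L)^k\,e^{-m/L^2}\,\|F\|.
\]
\end{lemma}

\begin{proof}
We may assume $a\ne0$ and $\|F\|=1$. The function
$\phi(z)=(\im z)^{k/2}|F(z)|$ is invariant under $U^L$ and is at most
$1$. Since $|F|\le1$ on the line $\im z=1$, the maximum principle for
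$F/q^m$ gives $|F(w)|\le e^{-2\pi m(\im w-1)}$ for $\im w\ge1$. Hence
\[
\phi(w)\le2^ke^{-2\pi m}\qquad\text{if } 2\le\im w\le4.
\]
Put $t=1/(4L^2)$. For $z=x+it$ with $|x+1/L|\le t$ we have
\[
\im(U^Lz)=\frac{t}{L^2\bigl((x+1/L)^2+t^2\bigr)}\in[2,4].
\]
So the periodic function $x\mapsto\log\phi(x+it)$ is nowhere positive,
and is at most $k\log2-2\pi m$ on an interval of length $2t<1$.
Jensen's inequality for $F/q^m$ on the circle $|q|=e^{-2\pi t}$ now
gives
\begin{align*}
\log|a|&\le2\pi mt+\frac k2\log\frac1t+\int_0^1\log\phi(x+it)\,dx\\
&\le2\pi mt+k\log(2L)+2t\,(k\log2-2\pi m)\\
&\le k\log(4L)-2\pi mt.
\end{align*}
It remains to note that $2\pi t>1/L^2$.
\end{proof}

\begin{prop}\label{prop:upper}
There is an absolute constant $C$ such that
$[\SLZ:G_L]\le CL^2\log L$ for all $L\ge2$.
\end{prop}

\begin{proof}
It suffices to prove this bound for the common stabilizer $G$ of
finitely many elements of $R_L$, because such a $G$ of largest index
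then equals $G_L$. Each nontrivial coset of $G$ fixes only a proper
subspace of the $\QQ$-span of these elements. Avoiding these finitely
many subspaces, we find $h\in R_L$ whose stabilizer is exactly $G$.
Let $D=[\SLZ:G]$. Since $h$ has $D$ distinct translates $h\circ\g$,
the powers $1,h,\dots,h^{D-1}$ are linearly independent over $\CC(j)$.

Choose $s\ge1$ so that $\Delta^sh^u$ is a cusp form for $0\le u<D$,
and let $B$ be the largest norm of these forms. Let
$A=\max(1,\|\Delta^2\|,\|\Delta^2j\|)$, an absolute constant. For
$n\ge1$, consider the $d=Dn$ cusp forms
\begin{equation}\label{eq:forms}
(\Delta^sh^u)\,(\Delta^2j)^v\,(\Delta^2)^{n-v},
\qquad0\le u<D,\quad0\le v<n,
\end{equation}
of weight $k=12s+24n$ for $G$. They are linearly independent, lie in
$\ZZ[[q]]$, and have norm at most $BA^n$. The nonzero elements of
their span have exactly $d$ different orders of vanishing at infinity,
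say $1\le m_1<\dots<m_d$. In particular, an element of the span is
determined by its coefficients at $q^{m_1},\dots,q^{m_d}$.

We count the $H^d$ linear combinations of the forms \eqref{eq:forms}
with multipliers in $\{1,\dots,H\}$. If two of them have the same
coefficients at $q^{m_1},\dots,q^{m_{i-1}}$, then their difference is
$O(q^{m_i})$ and has norm at most $HdBA^n$. By Lemma \ref{lem:jensen},
their coefficients at $q^{m_i}$ differ by at most $HX_i$, where
\[
X_i=dBA^n(4L)^ke^{-m_i/L^2}.
\]
The coefficient at $q^{m_i}$ is an integer, so it takes at most
$1+HX_i$ values once the earlier ones are given. Therefore
$H^d\le\prod_i(1+HX_i)$, and letting $H\to\infty$ shows that
$\prod_iX_i\ge1$. As $\sum_im_i\ge d^2/2$, we obtain
\[
\frac{Dn}{2L^2}\le\log(DnB)+n\log A+(12s+24n)\log(4L).
\]
Dividing by $n$ and letting $n\to\infty$ gives
$D\le2L^2\bigl(\log A+24\log(4L)\bigr)$.
\end{proof}

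\section{Dilates of a noncongruence modular function}\label{sec:lower}

Let $f$ be a modular function. For a positive integer $\ell$, the
dilate $f_\ell(z)=f(\ell z)$ is again a modular function. Conjugation
by $\sm{\ell}{0}{0}{1}$ is a homomorphism
\[
\G_0(\ell)\longrightarrow\SLZ,\qquad
\g=\begin{pmatrix}a&b\\ \ell c&d\end{pmatrix}\longmapsto
\g^*=\begin{pmatrix}a&\ell b\\ c&d\end{pmatrix},
\]
and $f_\ell(\g z)=f(\g^*(\ell z))$. Thus
\begin{equation}\label{eq:star}
\g\text{ fixes }f_\ell\quad\Longleftrightarrow\quad
\g^*\text{ fixes }f.
\end{equation}

Assume now that $f\in\ZZ((q))$. Choose a normal subgroup of finite
index in $\SLZ$ that fixes $f$, and let $N$ be four times its index.
Then $f$ is fixed by $T$ and by all $N$th powers in $\SLZ$. By
\eqref{eq:star},
\begin{equation}\label{eq:power}
\g^N\text{ fixes }f_\ell\quad\text{for every }\g\in\G_0(\ell).
\end{equation}
Taking $\g=U^\ell$ shows that $f_\ell\in R_{N\ell}$. We shall prove
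that $\G_1(N)$ fixes $f$.

\begin{lemma}\label{lem:primes}
Suppose that $\G_1(N)$ does not fix $f$. Then there is a reduced
residue class $\mathcal P$, contained in the class $-1$ modulo $N$,
such that for each prime $\ell\in\mathcal P$ some matrix
\[
\delta_\ell=U^xT^\eps U^y,\qquad x,y\in N\ZZ,\quad\eps=\pm1,
\]
lies in $\G_0(\ell)$, has diagonal entries that are squares modulo
$\ell$, and does not fix $f_\ell$.
\end{lemma}

\begin{proof}
Take $\delta=\sm abcd$ that lies in $\G_1(N)$ and does not fix $f$.
Both properties survive right multiplication by powers of $T$ and of
$U^N$. Since $a\equiv1\pmod4$ is nonzero, we can use $T$ to arrange
$b\ne0$, and then $U^N$ to arrange $a<0$. Now $|a|\equiv3\pmod4$, so
the Jacobi symbol $\bigl(\frac{\eps b}{|a|}\bigr)$ equals $1$ for one
choice of $\eps=\pm1$. As $a$ is prime to $Nb$, the conditions
\[
\ell\equiv-1\pmod N,\qquad\ell\equiv\eps b\pmod{|a|}
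\]
define a reduced residue class $\mathcal P$. For a prime
$\ell\in\mathcal P$, quadratic reciprocity and $a\equiv1\pmod4$ give
$\bigl(\frac a\ell\bigr)=\bigl(\frac\ell{|a|}\bigr)=1$.

Since $b\equiv\eps\ell\pmod{|a|}$, right multiplication by a power of
$T$ turns $\delta$ into a matrix $\sm{a}{\eps\ell}{c}{d'}\in\G_1(N)$
that does not fix $f$. By \eqref{eq:star}, the matrix
\[
\delta_\ell=\begin{pmatrix}a&\eps\\ \ell c&d'\end{pmatrix}
=U^{\eps(d'-1)}\,T^\eps\,U^{\eps(a-1)}
\]
does not fix $f_\ell$. Finally, $a\equiv d'\equiv1\pmod N$, and both
$a$ and $d'\equiv a^{-1}$ are squares modulo $\ell$.
\end{proof}

\begin{prop}\label{prop:lower}
In the situation of Lemma \ref{lem:primes}, let $\ell_1,\dots,\ell_r$
be distinct primes in $\mathcal P$ and put $L=N\ell_1\cdots\ell_r$.
Then $[\SLZ:G_L]\ge2^rL^2/4$.
\end{prop}

\begin{proof}
A modular function for $\G_1(L)$ becomes a cusp form after
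multiplication by a power of $\Delta$. By \cite[Theorem 3.52]{Shi} it
is therefore a $\CC$-linear combination of elements of $R_L$, and so
it is fixed by $G_L$. Such functions separate the points of the affine
curve $\G_1(L)\backslash\HH$. Hence $G_L\subset\pm\G_1(L)$, and the
latter group has index
$\frac12L^2\prod_{p\mid L}(1-p^{-2})\ge L^2/4$ in $\SLZ$.

The functions $f_{\ell_1},\dots,f_{\ell_r}$ also lie in $R_L$. We
claim that for each $\ell=\ell_i$, some element of $\G_1(L)$ moves
$f_\ell$ and fixes the other $r-1$ functions. The proposition follows,
because intersecting $\pm\G_1(L)$ with the $r$ stabilizers in turn
then gives a proper subgroup at each step.

Write $\delta_\ell=U^xT^\eps U^y$ as in Lemma \ref{lem:primes}. Choose
multiples $x',y'$ of $L/\ell$ that are congruent to $x,y$ modulo
$\ell$, and hence modulo $N\ell$. Put
\[
\g=U^{x'}T^\eps U^{y'}.
\]
As a word in $T$ and $U^{L/\ell}$, this matrix lies in $\G_1(L/\ell)$
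and fixes the other $r-1$ functions. It moves $f_\ell$, because it
differs from $\delta_\ell$ on each side by a power of $U^{N\ell}$,
which fixes $f_\ell$.

Let $e=(\ell-1)/2$. Since $\g\equiv\delta_\ell\pmod\ell$, we have
$\g\in\G_0(\ell)$, and Euler's criterion gives $\g^e\in\G_1(\ell)$.
Thus $\g^e\in\G_1(L)$. From $\ell\equiv-1\pmod N$ and $4\mid N$ we see
that $e$ is prime to $N$. Now $\g^N$ fixes $f_\ell$ by
\eqref{eq:power} and $\g$ does not, so $\g^e$ does not. Hence $\g^e$
is the required element.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:KL} and \ref{thm:all}]
First let $f\in\ZZ((q))$ be a modular function, with $N$ as above.
Suppose that $\G_1(N)$ does not fix $f$, and let
$\ell_1<\ell_2<\cdots$ be the primes in $\mathcal P$. Propositions
\ref{prop:upper} and \ref{prop:lower} give
\[
2^r\le4C\log(N\ell_1\cdots\ell_r)\le4C(r+1)\log\ell_r
\qquad(r\ge2).
\]
Then $\sum_r1/\ell_r$ converges, contrary to Dirichlet's theorem. So
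$\G_1(N)$ fixes $f$.

Next let $g\in\ZZ((q^{1/w}))$ be a modular function. Its dilate $g_w$
lies in $\ZZ((q))$, so it is fixed by some $\G_1(N)$. By
\eqref{eq:star}, $g$ is fixed by $\G(Nw)$. Proposition
\ref{prop:descent} of the appendix now shows that every modular
function with algebraically integral coefficients is fixed by a
congruence subgroup.

Finally, let $F$ be a modular form of weight $k$ for a finite index
subgroup $\G$, and suppose that $\alpha F$ has algebraically integral
coefficients for some $\alpha\ne0$. The form $\eta^2$ has weight $1$
for $\G(12)$, has no zeros on $\HH$, and is a unit of
$\ZZ((q^{1/12}))$. So the previous paragraph applies to
$\alpha F\eta^{-2k}$. It follows that the stabilizer of $F$ under the
weight $k$ action is a congruence subgroup. It contains $\G$, hence
$\G^c$. This is (UBD) for $\G$, which proves Theorem \ref{thm:all}
and its special case Theorem \ref{thm:KL}.
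\end{proof}

\section{Appendix}

The following reduction is known
(cf.\ \cite[Remarks 6.3.1 and 6.3.2]{CDT}). The proof given here is
independent of the preceding sections.

\begin{prop}\label{prop:descent}
A modular function $g$ with algebraically integral Fourier
coefficients is a $\CC$-linear combination of modular functions with
Fourier coefficients in $\ZZ$.
\end{prop}

\begin{proof}
Let $\sigma$ be an automorphism of $\CC$, acting on series and
polynomials through their coefficients. We first show that $g^\sigma$
is the expansion of a modular function. The product of $X-g\circ\g$
over the distinct translates of $g$ equals $P(X,j)$ for a polynomial
$P$ over $\CC$, monic in $X$. For $c\in\CC$, let $e(c)$ be $3$ if
$c=0$, $2$ if $c=1728$, and $1$ otherwise. At any point of $\HH$ where
$j=c$, there is a local coordinate $u$ with $j=c+u^{e(c)}$. Hence
$P(X,c+u^{e(c)})$ splits into linear factors over $\CC[[u]]$ for every
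$c$. Since $\sigma$ fixes $0$ and $1728$, the same is true of
$P^\sigma$. The roots converge, being algebraic over $\CC(u)$.

Thus $P^\sigma(X,j(z))$ splits into holomorphic linear factors near
each point of $\HH$. As $\HH$ is simply connected, it equals
$\prod_i(X-g_i(z))$ with each $g_i$ holomorphic on $\HH$. The $g_i$
are permuted by $\SLZ$ and are bounded by a polynomial in $|j|$, so
they are modular functions. The expansion of $j$ is rational, so
$P^\sigma(g^\sigma,j)=0$ as a formal series. Therefore $g^\sigma$ is
the expansion of one of the $g_i$.

The relation $P(g,j)=0$ is a linear dependence among series $g^aj^b$
with algebraic coefficients, so these series are already dependent
over $\overline\QQ$. Hence $g$ is algebraic over $\QQ(j)$. It
therefore has finitely many conjugates $g^\sigma$, and its
coefficients lie in a number field $K$. Write $g=\sum_i\omega_ih_i$,
where $(\omega_i)$ is an integral basis of $K$ and the $h_i$ are
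series with coefficients in $\ZZ$. Then
$g^\sigma=\sum_i\sigma(\omega_i)h_i$ for each embedding $\sigma$ of
$K$ in $\CC$, and the matrix $(\sigma(\omega_i))$ is invertible. So
each $h_i$ is a linear combination of the $g^\sigma$, and is a modular
function.
\end{proof}

\end{document}
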